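\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{partOne}{Six Squares Theorem, Part I}
\newtheorem*{partTwo}{Six Squares Theorem, Part II}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{context}[equation]{Context}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
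\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{A six squares theorem for real threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pfister showed that a nonnegative real polynomial in $n$ variables is a sum of
$2^n$ squares of rational functions, and asked whether this bound is optimal.
We show that six squares suffice in three variables and that eight suffice in
four. The first bound holds in every field of transcendence degree three
over~$\R$. It implies that the largest level of a nonreal field of this kind is
exactly four. We deduce that Pfister's bound is not optimal for any $n\geq 3$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $f$ be a real polynomial in $n$ variables that takes no negative values.
By Artin's solution of Hilbert's 17th problem \cite{Artin}, $f$ is a sum of
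squares in $\R(x_1,\dots,x_n)$, and Pfister \cite{Pf67} proved that $2^n$ squares
are enough. His theorem can be phrased using two invariants of a field $K$.
The {\em Pythagoras number} $p(K)$ is the least $m$ such that every sum of squares
in $K$ is a sum of $m$ squares. We call $K$ {\em nonreal} if $-1$ is a sum of
squares in $K$, and {\em real} otherwise. The {\em level} $s(K)$ of a nonreal field
is the least number of squares needed for $-1$. If $K$ has transcendence degree $n$
over $\R$, then
\[
  p(K)\leq 2^n, \qquad\text{and}\qquad s(K)\leq 2^n\quad\text{if $K$ is nonreal.}
\]
In \cite[\S4, Problem~1]{PfICM}, Pfister asked whether
$p(\R(x_1,\dots,x_n))=2^n$. See also \cite[Question~0.2]{BeLow}.

For $n=2$ the upper bound goes back to Hilbert \cite{Hilbert}, and Cassels, Ellison
and Pfister \cite{CEP} showed that it is attained. Colliot-Th\'el\`ene \cite{CT}
gave another proof using the Noether--Lefschetz theorem. For $n\geq3$, the best
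bounds that we know of in the literature are
\[
  n+2\leq p(\R(x_1,\dots,x_n))\leq 2^n
\]
(see \cite[p.~97]{PfBook}). Pfister's bounds have been lowered under restrictions on
the degree or on the geometry. Benoist \cite{BeLow} obtained $2^n-1$ squares for
polynomials of low degree, for example seven squares in three variables up to
degree six. Benoist and Wittenberg \cite{BW} went further in low degree, and lowered
the bound on the level for geometrically uniruled threefolds and fourfolds.
Wu \cite{Wu} did so for certain fivefolds and sevenfolds, under hypotheses of
rational connectedness. Beraldo's recent proof of Lang's conjecture \cite{Beraldo}
applies to all nonreal function fields, but for the level it gives $2^n$ again.

Here we answer Pfister's question, with no hypothesis on the degree or the
geometry. Most of the paper concerns the following situation.

\begin{context}\label{context}
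$K$ is a field containing $\R$, of transcendence degree at most three over $\R$.
\end{context}

\begin{partOne}
If the field $K$ of Context~\ref{context} is real, then $p(K)\leq 6$. In particular,
every nonnegative real polynomial in three variables is a sum of six squares of
rational functions.
\end{partOne}

This is Theorem~\ref{thm:one}. Given a sum of squares in $K$, we fiber a model of
$K$ in curves over the projective plane. Over one region of the real plane the
curves have no real points, so by a theorem of Witt \cite{Witt}, $-1$ is a sum of two
squares on each smooth one. Over a line in the boundary of this region there is an
explicit algebraic representation of $-1$. We extend it to an analytic family over
the whole region, approximate that family by one branch of an algebraic function,
and take a norm. The result is a sum of four squares in $K$ that depends on only two
variables and has prescribed signs. Pfister's theorem in two variables then finishes
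the proof.

\begin{partTwo}
If the field $K$ of Context~\ref{context} is nonreal, then $s(K)\leq4$, and this bound
is attained. Whether or not $K$ is real, $p(K(t))\leq 8$. In particular, every
nonnegative real polynomial in four variables is a sum of eight squares of rational
functions.
\end{partTwo}

This is Theorem~\ref{thm:two}. It starts an induction, carried out in
Theorem~\ref{thm:all}, which shows that the answer to Pfister's question is negative
for every $n\geq3$. We determine the largest level in dimension three, but not the
exact Pythagoras numbers. Our results leave the values $5$ and $6$ in three variables,
and $6$, $7$, and $8$ in four.

Several ingredients have close precedents. Moving a class along a pencil from a
special member is in the spirit of the work of de Jong \cite{dJ} and Benoist
\cite{BePI} on the period-index problem. Benoist \cite{BeNL} showed by Hodge theory
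that the surfaces of level two are dense among the surfaces in $\PP^3$ without real
points. Approximation by projecting to the nearest point of a variety is due to Nash
\cite{Nash}.

Section~\ref{sec:norms} recalls what we need about quadratic forms and constructs
norms with prescribed signs. Section~\ref{sec:six} contains the geometry and the proof
of Part~I. In Section~\ref{sec:level} we pass to the level and prove Part~II, and in
Section~\ref{sec:higher} we turn to more variables.

\section{Sums of squares and norms}\label{sec:norms}

\subsection{Quadratic forms}
All fields have characteristic zero. We write $D_K(m)$ for the set of nonzero sums of
$m$ squares in $K$, and $m\qf1$ for the form $x_1^2+\dots+x_m^2$. A {\em similarity
factor} of a form $\varphi$ is an element $c\in K^\times$ with $c\varphi\cong\varphi$.
The similarity factors form a group, which is all of $K^\times$ if $\varphi$ is
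hyperbolic. A $k$-fold {\em Pfister form} is a product
$\qf{1,a_1}\otimes\dots\otimes\qf{1,a_k}$.

The following results are classical. For (1)--(3) see \cite[Chapters VII, X,
and XI]{Lam}, and for (4) and (5) see \cite{Pf67} and \cite[Chapters 6 and 7]{PfBook}.

\begin{theorem}\label{thm:facts}\
\begin{enumerate}
\item {\rm(Pfister)} An isotropic Pfister form is hyperbolic. The nonzero values of a
Pfister form are exactly its similarity factors, so $D_K(2^k)$ is a group. The level
of a nonreal field is a power of two.
\item {\rm(Springer)} An anisotropic form stays anisotropic over an extension of odd
degree.
\item {\rm(Scharlau)} If $\varphi$ is a form over $K$ and $K'/K$ is finite, then the
norm of a similarity factor of $\varphi_{K'}$ is a similarity factor of $\varphi$.
\item {\rm(Pfister)} If $F$ has transcendence degree at most two over $\R$, then every
$2$-fold Pfister form over $F$ represents every nonzero sum of squares.
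\item {\rm(Milnor)} If $K$ is real and every finite nonreal extension of $K$ has level
at most $2^{k-1}$, then $p(K(t))\leq2^k$.\qed
\end{enumerate}
\end{theorem}

We will use (4) in the following form.

\begin{lemma}\label{lem:surface}
Let $F$ have transcendence degree two over $\R$, and let $a,u\in F^\times$. Suppose
that $u$ is positive in every ordering of $F$ in which $a$ is positive. Then $u=A+aA'$,
where $A$ and $A'$ are sums of two squares in $F$.
\end{lemma}

\begin{proof}
We must show that $u$ is a similarity factor of $\varphi=\qf{1,1,a,a}$. We know that
$a$ and all nonzero sums of squares are similarity factors of $\varphi$. By the theory
of Artin and Schreier, $u=c_1+ac_2$ with $c_1$ and $c_2$ sums of squares, and we may
assume that both are nonzero. It is then enough to treat $v=1+ac$, where $c=c_2/c_1$.

The Pfister form $\psi=\qf{1,1,-v,-v}$ represents $c$, by Theorem~\ref{thm:facts}(4),
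and it represents $1-v=-ac$. So $-a$ is a similarity factor of $\psi$. Hence
$\psi\otimes\qf{1,a}\cong\varphi\otimes\qf{1,-v}$ is hyperbolic, which gives
$v\varphi\cong\varphi$.
\end{proof}

\subsection{Norms with prescribed signs}
We say that a nonzero rational function on $\PP^d$ is {\em generically positive} on an
open subset of $\PP^d(\R)$ if it is positive there outside a proper algebraic subset,
and similarly for negative.

A quasi-projective real variety has an affine open subset containing all of its real
points. Indeed, choose forms of a common positive degree that define its boundary in a
projective closure, and remove the zero locus of the sum of their squares. So it costs
nothing to assume that $P$ is affine in the next result.

\begin{proposition}\label{prop:norm}
Let $F=\R(\PP^d)$. Let $P\subset\Aff^N$ be a closed real subvariety, and let
$\kappa\colon P\to\PP^d$ be a smooth morphism. Let $T\subset\PP^d(\R)$ be a compact
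semialgebraic set whose interior $T^\circ$ is nonempty and connected. Let $h\in F$ be
regular on $\PP^d(\R)$ and negative on $T^\circ$. Suppose that there are a continuous
section $\xi\colon T\to P(\R)$ of $\kappa$, a vector $w_1\in F^N$ that is regular on $T$,
and a constant $c$ such that
\begin{equation}\label{eq:close}
  \|\xi-w_1\|\leq c\,|h|\quad\text{on $T$.}
\end{equation}
Then there are a finite extension $E/F$, an $E$-point of the generic fiber of $\kappa$,
and an element $e\in E^\times$, such that $N_{E/F}(e)$ is generically negative on $T^\circ$
and generically positive on $\{h>0\}$.
\end{proposition}

\begin{proof}
For $b\in\PP^d(\R)$, the fiber $P_b(\R)$ is a closed submanifold of $\R^N$. Call
$z\in P_b(\R)$ a {\em foot} of $w\in\R^N$ if $w-z$ is orthogonal to $T_zP_b(\R)$.
Consider the map
\[
  (z,v)\mapsto(\kappa(z),z+v),\qquad z\in P(\R),\quad v\perp T_zP_{\kappa(z)}(\R),
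\]
with values in $\PP^d(\R)\times\R^N$. It is injective on the zero section and is a local
analytic isomorphism along it. So it is an open embedding on a neighborhood of the
compact set $\xi(T)\times\{0\}$. It follows that there is a $\delta>0$ with the following
property. If $b\in T$ and $\|w-\xi(b)\|<\delta$, then $w$ has exactly one foot in $P_b(\R)$
at distance less than $\delta$ from $w$. This foot is the point of $P_b(\R)$ nearest to
$w$, and it depends analytically and semialgebraically on $(b,w)$.

Choose $\lambda>0$ with $\lambda\delta^2>\max_T|h|$. We claim that there is a
$w\in F^N$, regular on $T$, such that
\begin{equation}\label{eq:closer}
  \lambda\|\xi-w\|^2\leq|h|/2\quad\text{on $T$.}
\end{equation}
Given $\eta>0$, take a continuous $\chi\colon T\to[0,1]$ that is $0$ where $|h|\leq\eta$
and $1$ where $|h|\geq2\eta$. The map $\chi\cdot(\xi-w_1)/h$, extended by zero, is
continuous on $T$. By the Stone--Weierstrass theorem it is uniformly within $\eta$ of
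some $w_2\in F^N$ that is regular on $\PP^d(\R)$. Put $w=w_1+hw_2$. By \eqref{eq:close},
\[
  \|\xi-w\|\leq(1-\chi)\,c\,|h|+\eta|h|
  \leq\Bigl(c\sqrt{2\eta}+\eta\max_T\sqrt{|h|}\Bigr)\sqrt{|h|},
\]
which gives \eqref{eq:closer} when $\eta$ is small.

In particular $\|\xi-w\|<\delta$ on $T$. For $b\in T^\circ$, let $\zeta(b)$ be the point
of $P_b(\R)$ nearest to $w(b)$. Then $\zeta$ is an analytic semialgebraic section over the
connected set $T^\circ$. The Zariski closure $V\subset P$ of its image is therefore
irreducible of dimension $d$ \cite[\S8.4]{BCR}. Let $E=\R(V)$, a finite extension of $F$.
The generic point of $V$ is the required $E$-point. With $z$ denoting the vector of
coordinates on $\Aff^N$, put
\[
  e=h+\lambda\,(z-w)\cdot(z-w)\in E.
\]
For $b\in T^\circ$ we have $\|\zeta(b)-w(b)\|\leq\|\xi(b)-w(b)\|$, so \eqref{eq:closer}
gives $e(\zeta(b))<0$. In particular $e\neq0$.

Choose a dense Zariski open set $U\subset\PP^d$ over which $V$ is finite \'etale, $h$ and
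$w$ are regular, and $e$ is invertible. The condition that $w(\kappa(z))-z$ be orthogonal
to the tangent space of the fiber is Zariski closed. It holds on the image of $\zeta$,
hence at all points of $V$ over $U$.

For $b\in U(\R)$, the value of $N_{E/F}(e)$ at $b$ is the product of the values of $e$ on
$V_b(\C)$. Pairs of conjugate points contribute positive factors, so only the real points
affect the sign. If $h(b)>0$, then $e$ is positive at all of them. If $b\in T^\circ$, then
$e$ is negative at $\zeta(b)$. Any other real point of $V_b$ is a foot of $w(b)$ at distance
at least $\delta$, and there $e\geq h(b)+\lambda\delta^2>0$.
\end{proof}

\section{The six squares theorem}\label{sec:six}

Until Theorem~\ref{thm:one}, we assume that $K$ is real and finitely generated of
transcendence degree three over $\R$, and we fix a nonzero sum of squares $f_0\in K$.
We write $\sigma$ for complex conjugation on the complex points of a real variety.
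Note that a section of the square of a line bundle has a well-defined sign at each
real point.

\begin{lemma}\label{lem:net}
There are a smooth projective model $X$ of $K$, an ample line bundle $M$ on $X$, and
sections $f\in H^0(X,M^2)$ and $a_1,\dots,a_4\in H^0(X,M)$ with the following
properties, where
\[
  g=a_1^2+a_2^2\qquad\text{and}\qquad\rho=a_1^2+a_2^2+a_3^2+a_4^2.
\]
\begin{enumerate}
\item The sections $f$, $g$, and $\rho$ are linearly independent.
\item $f/g\in f_0\cdot D_K(2)$.
\item For every $t\in[0,1]$, the zero scheme $Y_t$ of $(1-t)\rho+t(f-g)$ is a smooth,
geometrically irreducible surface without real points.
\end{enumerate}
\end{lemma}

\begin{proof}
By resolution of singularities, choose $X$ so that the divisor of $f_0$ has simple normal
crossings. Since $K$ is real, $X$ is geometrically irreducible. Write the divisor as
$2D+S$ with $S$ effective and reduced. At a real point of $S$, an equation of $S$ would be
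a product of distinct local coordinates, and $f_0$ would change sign. So
$S(\R)=\emptyset$. With $M_0=\cO(-D)$, we can thus write $f_0=f_1/m^2$, where $m$ is a
rational section of $M_0$, and $f_1\in H^0(X,M_0^2)$ has divisor $S$ and is positive on
$X(\R)$.

Choose a very ample $H$ such that $M=M_0\otimes H^2$ is ample and its sections realize
arbitrary $1$-jets at any two distinct complex points. Consider the pairs $(c_1,c_2)$ of
sections of $H^2$ without a common real zero. They form an open set. It is not empty,
because we can take for $c_1$ the sum of the squares of a basis of $H^0(X,H)$. For a
general pair in this set, the divisor of $c_1+ic_2$ is reduced and irreducible, and is
different from its conjugate and from the components of $S_\C$. Put
$f=f_1(c_1^2+c_2^2)$. Then $f$ is positive on $X(\R)$. Its divisor is reduced, so the
singular locus of this divisor has complex dimension at most one. Because $D_K(2)$ is a
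group, (2) holds whenever $g\neq0$.

It remains to choose $a=(a_1,\dots,a_4)$ in the real vector space $H^0(X,M)^4$. Put
$\gamma_1^\pm=a_1\pm ia_2$ and $\gamma_2^\pm=a_3\pm ia_4$. The equation of $Y_t$ is
\[
  F_t=tf+(1-2t)\gamma_1^+\gamma_1^-+(1-t)\gamma_2^+\gamma_2^-.
\]
Let $y\in X(\C)$ be nonreal. Applying the condition on jets to $y$ and $\sigma y$, we see
that the real linear map sending $a$ to the $1$-jets at $y$ of the four sections
$\gamma_k^\pm$ is surjective. Taking $y$ with $f(y)\neq0$, we conclude that (1) holds for
some $a$, hence for general $a$.

Next we bound the dimension of the semialgebraic set of triples $(a,t,y)$ for which $y$ is
nonreal and the $1$-jet of $F_t$ vanishes at $y$. Call $\gamma_k^\pm$ {\em active} if the
coefficient of $\gamma_k^+\gamma_k^-$ in $F_t$ is not zero. All four sections are active
unless $t\in\{1/2,1\}$, in which case two are. There are three cases.
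\begin{itemize}
\item Some active $\gamma_k^\pm$ is nonzero at $y$. Then the $1$-jet of $\gamma_k^\mp$ is
determined by the other three jets. This has real codimension $8$ in $a$, while $(t,y)$
has $7$ real parameters.
\item All active sections vanish at $y$, and $t\notin\{1/2,1\}$. This again has real
codimension $8$.
\item All active sections vanish at $y$, and $t\in\{1/2,1\}$. This has real codimension
$4$. Now $F_t$ has the same $1$-jet at $y$ as $tf$, so $y$ is a singular point of the
divisor of $f$, and $(t,y)$ has at most $2$ real parameters.
\end{itemize}
So, for $a$ outside a semialgebraic set of positive codimension, no $Y_t$ has a nonreal
singular point. Also, four general sections have no common zero on the threefold $X$, so
$\rho>0$ on $X(\R)$ for general $a$.

Choose $a$ satisfying all of these conditions, and so small that $g<f$ on the compact set
$X(\R)$. Then $F_t>0$ on $X(\R)$, so $Y_t$ has no real points and is smooth. As an ample
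divisor it is geometrically connected, hence geometrically irreducible.
\end{proof}

We now use the net spanned by $f$, $g$, and $\rho$ to fiber $X$ in curves.

\begin{definition}\
\begin{itemize}
\item Let $\Phi\colon X\dashrightarrow\PP^2$ be given by $[x_0:x_1:x_2]=[f:g:\rho]$.
\item Let $\cC\subset X\times\PP^2$ be the subscheme defined by the $2\times2$ minors of
the matrix with rows $(f,g,\rho)$ and $(x_0,x_1,x_2)$. Let $\pi\colon\cC\to\PP^2$ be the
projection, with fibers $C_b$.
\item Let $\Lambda$ be the line $x_2=0$, and let $\cC_\Lambda=\pi^{-1}(\Lambda)$. The
projection to $X$ maps the scheme $\cC_\Lambda$ into $Y_0$.
\item Let $R\subset\PP^2(\R)$ be the compact set on which $(x_0-x_1)x_2\leq0$. It is the
union of the real loci of the lines $\ell_t=\{(1-t)x_2+t(x_0-x_1)=0\}$ for $t\in[0,1]$.
Note that $\ell_0=\Lambda$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:family}
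The map $\Phi$ is dominant. There is a Zariski open set $B\subset\PP^2$ containing $R$
over which $\pi$ is flat with fibers of dimension one. For $b\in R$, the curve $C_b$ lies
in some $Y_t$, hence has no real points.
\end{lemma}

\begin{proof}
The lines of $\PP^2$ correspond to the members of the net, with $\ell_t$ corresponding to
$Y_t$. The fiber $C_b$ is the intersection of the members given by any two lines through
$b$. Since $Y_t$ is reduced and irreducible, it lies in no other member. So $C_b$ is a curve
in $Y_t$ for all $b\in\ell_t$. For the same reason $\Phi$ is not constant on $Y_t$. The
closure of the image of $\Phi$ thus contains infinitely many lines, and $\Phi$ is dominant.

Let $B$ be the open set over which the fibers have dimension one. There $\cC$ is a relative
complete intersection in $X\times B$, so it is flat over $B$.
\end{proof}

From now on we regard $F=\R(\PP^2)$ as a subfield of $K$ by means of $\Phi$.

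A {\em quaternionic line bundle} on a space with an involution $\sigma$ is a complex line
bundle together with an antilinear lift $j$ of $\sigma$ such that $j^2=-1$. In the
holomorphic case we require $j$ to be antiholomorphic. If $u$ is a holomorphic section,
then so is $j\circ u\circ\sigma$, which we abbreviate to $ju$. The basic example is
$\cO(1)$ on $\PP^1(\C)$, with the involution $[u:v]\mapsto[-\bar v:\bar u]$.

The surface $Y_0$ has the equation $\gamma_1^+\gamma_1^-+\gamma_2^+\gamma_2^-=0$, and the
four sections $\gamma_k^\pm$ have no common zero. So the formulas
\[
  [\gamma_1^+:\gamma_2^+]=[-\gamma_2^-:\gamma_1^-]
\]
define an equivariant holomorphic map $Y_0(\C)\to\PP^1(\C)$. Let $\cN_0$ be the pullback of
$\cO(1)$. It is a holomorphic quaternionic line bundle on $Y_0(\C)$, and we use the same
name for its pullback to $\cC_\Lambda(\C)$. We will extend it over $R$, first continuously
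and then holomorphically. Write $Z\subset\cC(\C)$ for the preimage of $R$, and
$Z_\Lambda\subset Z$ for the preimage of $\Lambda(\R)$. These sets are compact, and
$\sigma$ acts freely on them.

\begin{lemma}\label{lem:top}
The restriction of $\cN_0$ to $Z_\Lambda$ extends to a continuous quaternionic line bundle
on $Z$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:net}(3), the projection from
$\mathcal Y=\{(y,t):y\in Y_t(\C)\}\subset X(\C)\times[0,1]$ to $[0,1]$ is a proper
submersion. Give $X(\C)$ a $\sigma$-invariant Riemannian metric, and lift
$\partial/\partial t$ to the vector field on $\mathcal Y$ that is orthogonal to the fibers
in the product metric. Flowing back to $t=0$ gives an equivariant map
$\mathcal Y\to Y_0(\C)$.

A point $y$ that lies on two of the surfaces $Y_t$ lies on all of them. At such a point the
lifted vector field is $\partial/\partial t$ itself, so $\{y\}\times[0,1]$ is sent to $y$.
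Since $\mathcal Y$ is compact, our map descends to a continuous equivariant retraction
$r\colon\bigcup_tY_t(\C)\to Y_0(\C)$. By Lemma~\ref{lem:family}, the projection to $X(\C)$
maps $Z$ into $\bigcup_tY_t(\C)$, and it maps $Z_\Lambda$ into $Y_0(\C)$. The pullback of
$r^*\cN_0$ to $Z$ is the required extension.
\end{proof}

The set $R$ is a compact set of real points of the affine variety
$\{x_0^2+x_1^2+x_2^2\neq0\}$. So it is polynomially convex, and it has a basis of
$\sigma$-invariant Stein neighborhoods $\Omega\subset B(\C)$. Because $\pi$ is proper, the
sets $\cC_\Omega=\pi^{-1}(\Omega)$ form a basis of neighborhoods of $Z$. For a coherent
analytic sheaf $\cF$ on $\cC_\Omega$, Grauert's coherence theorem and Cartan's Theorem~B give
\begin{equation}\label{eq:leray}
  H^k(\cC_\Omega,\cF)=H^0(\Omega,R^k\pi_*\cF).
\end{equation}
This group vanishes for $k\geq2$, because the fibers are curves.

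\begin{proposition}\label{prop:bundle}
For some $\Omega$ there is a holomorphic quaternionic line bundle $\cN$ on $\cC_\Omega$ whose
restriction to $\cC_\Lambda(\C)\cap\cC_\Omega$ is isomorphic to $\cN_0$, as a holomorphic
quaternionic line bundle.
\end{proposition}

\begin{proof}
We work on $\bar Z=Z/\sigma$. Consider the sheaf on $\bar Z$ of germs along $Z$ of
holomorphic functions on $\cC(\C)$ that commute with conjugation. Let $\cI$ be the subsheaf
of those that restrict to $0$ on $\cC_\Lambda$, and let $\cU$ be the sheaf of invertible ones
that restrict to $1$. Define $\cI^0$ and $\cU^0$ in the same way, using continuous functions
on $Z$ and their restrictions to $Z_\Lambda$. The exponential map gives compatible exact
sequences
\[
  0\to\cZ\to\cI\to\cU\to1\qquad\text{and}\qquad0\to\cZ\to\cI^0\to\cU^0\to1.
\]
They have the same kernel $\cZ$. It is the sheaf of locally constant functions
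$Z\to2\pi i\Z$ that commute with conjugation and vanish on $Z_\Lambda$.

The group $H^2(\bar Z,\cI)$ is the $\sigma$-invariant part of the direct limit of the groups
\eqref{eq:leray}, where $k=2$ and $\cF$ is the ideal sheaf of $\cC_\Lambda$. So it vanishes,
and $H^2(\bar Z,\cU)\to H^3(\bar Z,\cZ)$ is injective. This map factors through
$H^2(\bar Z,\cU^0)$. Hence
\[
  H^2(\bar Z,\cU)\to H^2(\bar Z,\cU^0)
\]
is injective as well.

Now consider germs of holomorphic quaternionic line bundles equipped with an isomorphism to
$\cN_0$ over $\cC_\Lambda$. A small open set of $\bar Z$ is covered by two disjoint sheets,
and a quaternionic bundle over it amounts to a line bundle on one sheet. So these objects
exist locally on $\bar Z$, any two are locally isomorphic, and their sheaf of automorphisms
is $\cU$. They form a gerbe, whose class in $H^2(\bar Z,\cU)$ vanishes if and only if there
is a global object. The image of this class in $H^2(\bar Z,\cU^0)$ is the obstruction to the
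same problem for continuous bundles, which is zero by Lemma~\ref{lem:top}. So there is a
global object. It is defined on a neighborhood of the compact set $Z$, hence on some
$\cC_\Omega$.
\end{proof}

Let $W_l$ be the real form of $\PP^{2l-1}$ whose conjugation is
\[
  [u_1:v_1:\dots:u_l:v_l]\mapsto[-\bar v_1:\bar u_1:\dots:-\bar v_l:\bar u_l].
\]
It is the Severi--Brauer variety of the $l\times l$ matrices over Hamilton's quaternions.
So it has a point over an extension of $\R$ if and only if $4\qf1$ is hyperbolic over that
extension.

\begin{proposition}\label{prop:maps}
For some $l$ and $\Omega$, there are an equivariant holomorphic map
$\psi\colon\cC_\Omega\to W_l(\C)$ and a morphism of real varieties $\psi_0\colon Y_0\to W_l$
such that
\begin{enumerate}
\item for $b\in\Lambda(\R)$, the maps $\psi$ and $\psi_0$ have the same restriction to $C_b$;
\item for $b\in\Omega$, we have $H^1(C_b,\psi^*T_{W_l})=0$.
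\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cI_\Lambda$ be the ideal sheaf of $\cC_\Lambda$, and put $\cL=\cN\otimes M^m$, which is
again quaternionic. The bundle $M$ is ample relative to $\pi$. We use the theorem of Grauert
and Remmert on projective morphisms \cite[Chapter~IV, \S2]{BS}. It says that, near a compact
subset of the base, a coherent sheaf twisted by a high power of $M$ has no higher direct images
and is generated by its direct image. So, for large $m$ and after shrinking $\Omega$, we have
\[
  R^1\pi_*\cL=0\qquad\text{and}\qquad R^1\pi_*(\cI_\Lambda\cL)=0,
\]
and, by Cartan's Theorem~A, $\cI_\Lambda\cL$ is generated by finitely many global sections.
We may also assume that $\cN_0\otimes M^m$ is generated on $Y_0(\C)$ by global sections
$v_1,\dots,v_k$.

By \eqref{eq:leray}, $H^1(\cC_\Omega,\cI_\Lambda\cL)=0$. So the pullbacks of $v_1,\dots,v_k$ to
$\cC_\Lambda(\C)\cap\cC_\Omega$ extend to sections $u_1,\dots,u_k$ of $\cL$. Let
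$u_{k+1},\dots,u_l$ generate $\cI_\Lambda\cL$. Together these sections generate $\cL$, and we put
\[
  \psi=[u_1:ju_1:\dots:u_l:ju_l],\qquad
  \psi_0=[v_1:jv_1:\dots:v_k:jv_k:0:\dots:0].
\]
Both maps are equivariant because $j^2=-1$. By GAGA, $\psi_0$ is a morphism of real varieties,
and (1) holds by construction.

Since $R^2\pi_*$ vanishes on coherent sheaves, $R^1\pi_*$ is right exact, so $H^1(C_b,\cL)=0$.
By the Euler sequence, $\psi^*T_{W_l}$ is a quotient of a sum of copies of $\cL$. As $C_b$ is a
curve, (2) follows.
\end{proof}

We apply Proposition~\ref{prop:norm} to this family of maps. Put
\[
  h=\frac{(x_0-x_1)x_2}{x_0^2+x_1^2+x_2^2},
\]
and consider the following closed triangle and open triangle in $\PP^2(\R)$:
\[
  T=\{x_0\leq0,\ x_1\geq0,\ x_2\geq0\},\qquad T'=\{x_0>0,\ x_1<0,\ x_2>0\}.
\]
Then $T\subset R$, the function $h$ is negative on $T^\circ$, and it is positive on $T'$.

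\begin{proposition}\label{prop:four}
There is an element $\nu\in F^\times$ that is a sum of four squares in $K$, is generically
negative on $T^\circ$, and is generically positive on $T'$.
\end{proposition}

\begin{proof}
Since $\cC$ is flat and projective over $B$, the morphisms from its fibers to $W_l$ are
parametrized by a real scheme $\Hom_B(\cC,W_l\times B)$. It is open in a Hilbert scheme, and so
is a disjoint union of quasi-projective schemes. It is smooth over $B$ at every morphism
$\varphi\colon C_b\to W_l$ with $H^1(C_b,\varphi^*T_{W_l})=0$. For these facts see
\cite[I.1.10 and II.1.7]{Kollar}.

The graph of $\psi$ is a flat analytic family of subschemes of $X(\C)\times W_l(\C)$. Hence
$\xi(b)=\psi|_{C_b}$ defines an equivariant holomorphic section of this scheme over $\Omega$.
By Proposition~\ref{prop:maps}(2), $\xi$ takes values in the locus that is smooth over $B$.
Since $R$ is compact, $\xi(R)$ lies in a quasi-projective open subset of that locus. Since
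$\xi(R)$ consists of real points, it even lies in an affine open subset $P$. Embed $P$ as a closed
subvariety of some $\Aff^N$.

We check \eqref{eq:close}. By Proposition~\ref{prop:maps}(1), the restriction of $\xi$ to
$\Lambda(\R)$ comes from the algebraic family of maps $\psi_0|_{C_b}$. Its coordinates are thus
regular functions on $\Lambda(\R)$, and these extend to regular functions on $\PP^2(\R)$
\cite[\S3.2]{BCR}. We can add a constant vector times $x_2^2/(x_0^2+x_1^2+x_2^2)$ to adjust the
value at the vertex $o=[0:0:1]$ of $T$. This gives a regular map $w_1$ that agrees with $\xi$ on
$\Lambda(\R)\cup\{o\}$.

Identify $T$ with the Euclidean triangle on which $-x_0+x_1+x_2=1$. There we have
$|h|\geq x_2(1-x_2)$. The map $\xi-w_1$ is analytic near $T$, and it vanishes on the edge
$x_2=0$ and at the vertex $x_2=1$. So $\|\xi-w_1\|$ is at most a constant times
$\min(x_2,1-x_2)$, which is at most $2|h|$.

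Proposition~\ref{prop:norm} now gives a finite extension $E/F$, a morphism $\cC_E\to W_l$, and an
element $e\in E^\times$ whose norm $\nu=N_{E/F}(e)$ has the required signs. The generic point of $X$
is a $K$-point of the generic fiber $\cC_F$. So $W_l$ has a point over $K\otimes_FE$. Write this
algebra as a product of fields $K_i$. Over each $K_i$ the form $4\qf1$ is hyperbolic, so $e$ is a
similarity factor. By Theorem~\ref{thm:facts}(3) and (1),
\[
  \nu=\prod_iN_{K_i/K}(e)\in D_K(4).\qedhere
\]
\end{proof}

\begin{theorem}[Six Squares Theorem, Part I]\label{thm:one}
Let $K$ be as in Context~\ref{context}. If $K$ is real, then $p(K)\leq6$.
\end{theorem}

\begin{proof}
A sum of squares $f_0\neq0$ is a sum of squares in a finitely generated subfield, so we may assume
that $K$ is finitely generated over $\R$. By Theorem~\ref{thm:facts}(4), we may assume that its
transcendence degree is three. The constructions above then apply.

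Put $u=x_0/x_1$ and $a=\nu x_2/x_1$ in $F$. Away from $\Lambda$, the set where $u<0$ is
$T^\circ\cup T'$. On $T^\circ$ the function $x_2/x_1$ is positive and $\nu$ is generically negative.
On $T'$ both signs are reversed. So $a$ is generically negative on the set where $u<0$. By the
Artin--Lang theorem \cite[\S4.1]{BCR}, no ordering of $F$ has $u<0$ and $a>0$.

Lemma~\ref{lem:surface} gives $u=A+aA'$, where $A$ and $A'$ are sums of two squares. In $K$ this reads
\[
  \frac fg=A+\nu\,\frac\rho g\,A'.
\]
By Lemma~\ref{lem:net}(2), $f_0=cf/g$ with $c\in D_K(2)$, and so
\[
  f_0=cA+c\,\nu\,\frac\rho g\,A'.
\]
The first term is a sum of two squares. In the second, each of $c$, $\nu$, $\rho/g$, and $A'$ is a sum
of four squares, and hence so is their product.
\end{proof}

\begin{remark}
The triangles $T^\circ$ and $T'$ lie on opposite sides of an edge contained in $\Lambda$. So $\nu$ has to
change sign exactly along $\Lambda$, and a nearby curve would not do. This is why we began with an
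algebraic bundle on $Y_0$ and kept it fixed at every step.
\end{remark}

\begin{remark}
The proof uses compactness and the Stone--Weierstrass theorem. It gives no bound on the degrees of the six
rational functions, and we make no claim about non-archimedean real closed ground fields.
\end{remark}

\section{Comparison with the level}\label{sec:level}

If $f$ is a nonzero sum of six squares in a field, then $-1$ is a sum of six squares after we adjoin
$\sqrt{-f}$. This link between the two invariants is due to Pfister (see \cite[Chapter~XI, \S2]{Lam}).
A standard argument with Sylow subgroups shows that it controls all nonreal function fields.

\begin{lemma}\label{lem:sylow}
Let $L$ be a finite nonreal extension of a real field $F$. There are an extension $L'/L$ of odd degree, a
real field $K'$ with $F\subset K'\subset L'$, and a nonzero sum of squares $f\in K'$, such that $-f$ is a
square in $L'$.
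\end{lemma}

\begin{proof}
Let $N/F$ be a Galois closure of $L$. Choose a Sylow $2$-subgroup $S'$ of $\operatorname{Gal}(N/L)$, and a
Sylow $2$-subgroup $S$ of $\operatorname{Gal}(N/F)$ that contains it. Let $L'$ and $F'$ be the fixed fields
of $S'$ and $S$. Both $L'/L$ and $F'/F$ have odd degree, so $F'$ is real by Theorem~\ref{thm:facts}(2).
Since $S$ is a $2$-group, $L'/F'$ is a tower of quadratic extensions. Some step of this tower goes from a real
field $K'$ to a nonreal field $K'(\sqrt{-f})$. No ordering of $K'$ extends to $K'(\sqrt{-f})$. So $f$ is
positive in every ordering of $K'$, and is therefore a sum of squares.
\end{proof}

\begin{theorem}[Six Squares Theorem, Part II]\label{thm:two}
Let $K$ be as in Context~\ref{context}. If $K$ is nonreal, then $s(K)\leq4$ and $p(K)\leq5$, and the level
$4$ occurs. Whether or not $K$ is real, $p(K(t))\leq8$.
\end{theorem}

\begin{proof}
Let $K$ be nonreal. To bound its level, we may assume that it is finitely generated over $\R$. It is then
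finite over a rational function field in at most three variables. Apply Lemma~\ref{lem:sylow} with $L=K$. By
Theorem~\ref{thm:one}, $f$ is a sum of six squares in $K'$, so $s(L')\leq6$. The level is a power of two, so
$s(L')\leq4$, and Springer's theorem gives $s(K)\leq4$. Every element of $K$ is a difference of two squares,
so $p(K)\leq5$. The function field of the quadric threefold $x_0^2+\dots+x_4^2=0$ has level exactly $4$, by a
theorem of Pfister \cite[Chapter~XI, \S2]{Lam}.

If $K$ is nonreal, then $s(K(t))\leq4$ and so $p(K(t))\leq5$. If $K$ is real, then all of its finite nonreal
extensions have level at most $4$, and Theorem~\ref{thm:facts}(5) gives $p(K(t))\leq8$.
\end{proof}

\section{Comparison with Pfister's bound in more variables}\label{sec:higher}

Once Pfister's bound on the level has been halved in dimension three, a simpler use of
Proposition~\ref{prop:norm} halves it in all higher dimensions. Our aim here is only to complete the answer to
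Pfister's question, and we do not claim that these bounds are close to optimal for large $d$.

\begin{theorem}\label{thm:all}
Let $d\geq3$. Every nonreal field of transcendence degree $d$ over $\R$ has level at most $2^{d-1}$, and
$p(\R(x_1,\dots,x_{d+1}))\leq2^d$. Consequently,
\[
  p(\R(x_1,\dots,x_n))=2^n\quad\text{if and only if}\quad n\leq2.
\]
\end{theorem}

\begin{proof}
For each $d$, the second bound follows from the first by Theorem~\ref{thm:facts}(5). The last assertion then
follows from Theorem~\ref{thm:one} and the known cases $n\leq2$. We prove the first bound by induction, the
case $d=3$ being Theorem~\ref{thm:two}.

Let $d\geq4$. It is enough to consider $L=\R(Y)$, where $Y$ is smooth and projective of dimension $d$ and has no
real points. Choose a finite morphism $q\colon Y\to\PP^d$, which is necessarily flat, and put $F=\R(\PP^d)$. The
sheaf $\cA=q_*\cO_Y$ is a vector bundle of algebras on $\PP^d$. Let $P\to\PP^d$ be the scheme of solutions in
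$\cA$ of the equation
\[
  z_0^2+\dots+z_d^2=-1.
\]
As the Weil restriction of a smooth affine quadric, $P$ is smooth and affine over $\PP^d$.

We construct a continuous section of $P$ over $\PP^d(\R)$. The preimage $Z\subset Y(\C)$ of $\PP^d(\R)$ is a
compact semialgebraic set of dimension $d$ on which $\sigma$ acts freely. Since the sphere $S^d$ is
$(d-1)$-connected, there is an equivariant map from $Z$ to $S^d$ with the antipodal action. Multiplying by $i$
gives a map $\alpha\colon Z\to\C^{d+1}$ that commutes with conjugation and satisfies $\sum\alpha_k^2=-1$.

For each real $b$, some element of $\cA_b^{d+1}$ takes the same values as $\alpha$ on the finite set $q^{-1}(b)$.
Extend these elements to local sections, and combine them by a fine enough partition of unity. We get a continuous
section $z$ of $\cA^{d+1}$ over $\PP^d(\R)$ such that $v=-\sum z_k^2$ satisfies $|v-1|<1/2$ on $Z$. The values of
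$v$ on $q^{-1}(b)$ are the eigenvalues of multiplication by $v$ on $\cA_b$. So the holomorphic functional calculus
gives a continuous section $v^{-1/2}$ of $\cA$, and $\xi=v^{-1/2}z$ is a continuous section of $P$.

Replace $P$ by an affine open subset containing its real points, and apply Proposition~\ref{prop:norm} with
$T=\PP^d(\R)$, $h=-1$, and $w_1=0$. We get a finite extension $E/F$ and a generically negative element
$\nu=N_{E/F}(e)$, such that $(d+2)\qf1$ is isotropic over every factor of $L\otimes_FE$. Because
$2^{d-1}\geq d+2$, the Pfister form $2^{d-1}\qf1$ is hyperbolic over these fields. As in
Proposition~\ref{prop:four}, we conclude that $\nu\in D_L(2^{d-1})$.

On the other hand, $-\nu$ is a sum of squares in $F$ by Artin's theorem, and $p(F)\leq2^{d-1}$ by induction. So
$-\nu\in D_L(2^{d-1})$ as well. Since $D_L(2^{d-1})$ is a group, it contains $-1$.
\end{proof}

\end{document}
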